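\documentclass{article}
\usepackage{amsmath,amssymb}
\def\E{\mathsf E}
\def\P{\mathsf P}
\def\Z{\mathbf Z}
\def\R{\mathbf R}
\def\s{\sigma}
\def\eps{\varepsilon}
\def\FF{{\cal F}}
\def\DD{{\cal D}}
\def\QQ{{\cal Q}}
\newtheorem{theo}{Theorem}
\newtheorem{lem}{Lemma}

\title{Local Energy Statistics at the Ground State\\ of Spin Glasses and Directed Polymers.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract}
The local REM conjecture of Bauke and Mertens concerns the interior of the spectrum of a disordered system. We determine the local statistics at its edge. For the Gaussian Edwards--Anderson spin glass in any dimension $d\ge2$, the excitation energies, multiplied by the volume, converge to the sums of the finite subsets of a Poisson process with a deterministic intensity $\rho$. The same constant governs the low temperature entropy, which is asymptotic to $\pi^2\rho T/6$. On the way we prove that at every temperature there is exactly one translation invariant joint law of couplings and spins. In particular, the periodic ground state metastate exists without passing to subsequences. For directed polymers in any dimension we obtain the same limiting spectrum up to a scale factor.

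\section{Introduction and results}

Bauke and Mertens \cite{BaMe} proposed to study a disordered system through the energy levels that lie closest to a prescribed value. They conjectured that, after rescaling, these levels form a Poisson process and belong to unrelated configurations, as in Derrida's Random Energy Model (REM). Their main example was the Edwards--Anderson (EA) spin glass.

The conjecture has been proved for number partitioning \cite{BCP,BCMN}, for mean field and short range spin glasses \cite{BK2}, and, by Kurkova \cite{Ku}, for directed polymers. In these works the prescribed energy is $o(N)$, where $N$ is the size of the system. With the normalization of the REM the conjecture can fail at higher energies \cite{BCMN}, and for the Generalized REM the behaviour beyond that point was found in \cite{BK3}. A variant in which configurations are sampled at random is studied in \cite{BGK,CF}.

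Both \cite{BK2} and \cite{Ku} ask what happens as the energy moves towards the edge of the spectrum. The edge is the part that matters at low temperature, and Bauke and Mertens already observed that their picture cannot hold there. Two questions arise. (i) Is there another universal law for the lowest levels of a finite dimensional system? (ii) If so, how is it related to the thermodynamics? For trees and for spherical mean field models the extremes are described by Poisson processes of exponential intensity, with or without decoration \cite{Ma,SZ}. To our knowledge no limit theorem of this kind was known for the EA model in any dimension $d\ge2$.

The open Ising chain suggests an answer. Its excitations are obtained by breaking any set of bonds, and the bonds are independent. So let $\xi_1<\xi_2<\cdots$ be the Poisson process on $\R_+$ of intensity one, and let
$$0=Q_1<Q_2<Q_3<\cdots$$
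be the sums $\sum_{j\in A}\xi_j$ over all finite sets $A$, in increasing order. This is the spectrum of a gas of independent two-level systems, the phenomenological model of glasses of \cite{AHV,Ph}; see \cite{FH} for spin glasses. We show that it is the exact answer in all dimensions.

Let $d\ge2$ and $N=L^d$. The EA Hamiltonian on the torus $(\Z/L\Z)^d$ is
$$H(\s)=-\sum_{xy}J_{xy}\s_x\s_y,\qquad \s_x=\pm1,$$
where the sum is over edges and the $J_{xy}$ are independent standard Gaussian variables. Identify $\s$ with $-\s$, and let $0=\Delta_1<\Delta_2<\cdots$ be the values of $H-\min H$.

\begin{theo}\label{t1}
For every $d\ge2$ there is a constant $\rho=\rho(d)\in\,]0,\infty[$ such that, for every $k$, as $L\to\infty$,
$$\rho N\,(\Delta_1,\ldots,\Delta_k)\ \to\ (Q_1,\ldots,Q_k)\qquad\hbox{in law.}$$
Moreover, the number of edges $xy$ at which $\s_x\s_y$ differs between the $k$th state and the ground state is tight.
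\end{theo}

The first gap is thus exponential, as in the interior of the spectrum, but the process is not Poisson. For instance, the exact relation $\Delta_4=\Delta_2+\Delta_3$ holds with probability tending to $1/2$.

The main obstacle in Theorem \ref{t1} is to show that $\rho$ is neither random nor dependent on a subsequence. It is a local statistic of the ground state, and in general such statistics were only known to converge along subsequences. Our second theorem removes this obstacle.

Call a {\it state at temperature $T\ge0$} a joint law of couplings $J$ and spins $\s$ on $\Z^d$ such that the $J_{xy}$ are independent standard Gaussian variables and, given $J$, the law of $\s$ is a Gibbs measure at temperature $T$. For $T=0$ this means that no flip of finitely many spins lowers the energy. The conditional law of $\s$ given $J$ is then a ground state metastate, in the terminology of \cite{AW,NS1,ADNS}.

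\begin{theo}\label{t2}
For every $d\ge2$ and $T\ge0$ there is exactly one translation invariant state $M_T$ at temperature $T$. The joint law of the couplings and of a Gibbs sample on the torus (a uniformly chosen ground state if $T=0$) converges weakly to $M_T$. The map $T\mapsto M_T$ is weakly continuous on $[0,\infty[$, and the limiting free energy is continuously differentiable for $T>0$.
\end{theo}

Hence the energy of the EA model has no jump at any temperature, in any dimension. Metastates were constructed along subsequences in \cite{AW,NS1}, and \cite{NS2} shows that they agree for boundary conditions related by a gauge transformation. Convergence along the full sequence was proved for the half-plane in \cite{ADNS}. Theorem \ref{t2} is about the joint law: it does not say how many ground states this law charges for a given $J$.

The constant of Theorem \ref{t1} can now be written down. For a set $F$ of edges put $K(F)=\sum_{xy\in F}J_{xy}\s_x\s_y$. Flipping the spins of a set $U$ costs $2K(\partial U)$, where $\partial U$ is the edge boundary. Two edges are {\it adjacent} if they lie on a common plaquette, and a {\it contour} is a connected set of the form $\partial U$, with $U$ finite and non-empty. Then
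\begin{equation}\label{rho}
\rho=\sum_D\rho_D,\qquad \rho_D=\lim_{\delta\downarrow0}\delta^{-1}M_0\big(2K(D)\le\delta\big),
\end{equation}
the sum being over contours modulo translations.

The next theorem answers question (ii). Let $S(T)$ be the limit of the mean entropy per site of the Gibbs measure on the torus, and let $e_0=\lim N^{-1}\E\min H$.

\begin{theo}\label{t3}
With $\rho$ as in Theorem \ref{t1},
$$S(T)=\frac{\pi^2}{6}\,\rho\,T\,(1+o(1)),\qquad T\to0.$$
For $0<u<|e_0|$, the quantity $N^{-1}\log\#\{k:\Delta_k\le uN\}$ converges in probability to a constant $\Sigma(u)$, and $\Sigma(u)=\pi\sqrt{\rho u/3}\,(1+o(1))$ as $u\to0$.
\end{theo}

This is the linear law predicted in \cite{AHV,Ph,FH}, with the constant identified as the density of the lowest excitations.

Finally we turn to the model of \cite{Ku}. Let $d\ge1$, and let $\eta(n,x)$, $n\ge1$, $x\in\Z^d$, be independent variables with a common density $f$ such that, for some $C,c>0$,
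\begin{equation}\label{f}
f\in C^1,\qquad f>0,\qquad |f'(x)|\le C(1+|x|)f(x),\qquad \int e^{cx^2}f(x)\,dx<\infty .
\end{equation}
A nearest neighbour path $\gamma$ of length $N$ starting at the origin has energy $\sum_{n=1}^N\eta(n,\gamma_n)$. In this model $\Delta_k$ denotes the difference between the largest and the $k$th largest of the $(2d)^N$ energies.

\begin{theo}\label{t4}
For directed polymers in any dimension $d\ge1$ and under (\ref{f}), for every $k\ge2$,
$$(\Delta_1,\ldots,\Delta_k)/\Delta_2\ \to\ (Q_1,\ldots,Q_k)/Q_2\qquad\hbox{in law.}$$
More precisely, every subsequence has a further subsequence along which $(N\Delta_k)_{k\ge1}$ converges in law to $(Q_k/\Theta)_{k\ge1}$, where $\Theta\in\,]0,\infty[$ is independent of $(Q_k)$. The number of steps at which the $k$th path differs from the optimal one is tight.
\end{theo}

We do not prove that $\Theta$ is a constant for polymers. The proof of Theorem \ref{t2} uses the gauge symmetry of the spin glass, which polymers do not have.

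\section{Proofs of the theorems.}

Theorems \ref{t1} and \ref{t4} rest on one criterion. For each $N$, let $I$ be a finite graph, with degrees bounded uniformly in $N$. Its vertices are called {\it sites} and carry independent weights $\omega_i$, whose common density satisfies (\ref{f}). We are given a deterministic family of subsets $s\subset I$, with energies $X(s)=\sum_{i\in s}\omega_i$. Let $s^*$ be the almost surely unique maximizer, and let $\FF$ be the family of all symmetric differences $s\triangle s^*$. Put $\kappa_i=\omega_i$ for $i\in s^*$ and $\kappa_i=-\omega_i$ otherwise. For $F=s\triangle s^*$,
$$\eps(F):=\sum_{i\in F}\kappa_i=X(s^*)-X(s)\ge0 .$$
A {\it droplet} is a non-empty connected member of $\FF$. Two sets are {\it separated} if their distance is at least $2$. We assume the following.

\begin{itemize}
\item[(A1)] There are $R_N\to\infty$ such that, if $D$ is a connected component of $F\in\FF$ and $|D|\le R_N$, then $D\in\FF$ and $F\setminus D\in\FF$. Any union of pairwise separated droplets belongs to $\FF$.
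\item[(A2)] There is a set $I^*$, determined by $s^*$, that contains at least half of the sites of each $F\in\FF$. For every $r$,
$\ \E\sum_{i:\,{\rm dist}(i,I^*)\le r}(1+\omega_i^2)\le C_rN$.
\end{itemize}
Let
$$\hat\rho=\hat\rho_N(R,\delta)=\frac1{N\delta}\,\#\{\hbox{droplets } D:\ |D|\le R,\ \eps(D)\le\delta\}.$$
Write $\QQ_\theta=\sum_k\delta_{Q_k/\theta}$ for $\theta>0$, and $\QQ_0=\delta_0$.

\begin{theo}\label{tc}
Assume (A1) and (A2). Every subsequence has a further subsequence along which $\sum_{F\in\FF}\delta_{N\eps(F)}$ converges in law, for the vague topology on $[0,\infty[$, to $\QQ_\Theta$, where $\Theta\in[0,\infty[$ is independent of $(Q_k)$. If $\hat\rho_N(R,\delta)$ tends in probability to a constant $\rho$ as $N\to\infty$, $\delta\to0$, $R\to\infty$, in this order, then $\Theta=\rho$. Moreover, for $\delta\le1$, $b>0$ and $R\le R_N$,
\begin{equation}\label{size}
\E\hat\rho\le C+C_R\delta,\qquad
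\P\big(\exists F\in\FF:\ \eps(F)\le b/N,\ |F|>R\big)\le Cb/R,
\end{equation}
where $C$ and $C_R$ do not depend on $N,\delta,b$, and $C$ does not depend on $R$.
\end{theo}

\noindent{\bf Informal proof of Theorem \ref{t1}.}
Once the ground state is known, the variables $K_{xy}=J_{xy}\s_x\s_y$ are Gaussians conditioned on a convex cone, namely that every cut has positive weight. A given edge belongs to an excitation of energy at most $\delta$ with probability $O(\delta)$. At $\delta=b/N$ this leaves a bounded number of edges, so the lowest excitations are made of a few small droplets. Increasing one $K_{xy}$ never leaves the cone. It shifts the energy of the droplet through $xy$ and leaves the others unchanged, which makes these energies a Poisson process, possibly of random intensity.

By gauge symmetry the cone is the same for every ground state. So the unconditional law of $K$ is itself uniformly log-concave, and this remains true at positive temperature. For such a law, a change of relative entropy of surface order cannot change any local statistic in the bulk. Boundary conditions produce only such a change, and so the intensity is a constant.

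\medskip
Some ingredients are borrowed. The one-site estimate (\ref{one}) below is the isolation argument of combinatorial optimization \cite{BV}, and $\phi_i$ is the flexibility of Newman and Stein \cite{NS3}. Step 3 of the next proof is a form of the Chen--Stein method. The cone on which a given configuration is optimal is also used in Eldan's work on chaos in mean field models \cite{El}. Convexity in optimal transport was used to prove uniqueness of an infinite volume measure, for the log-gas, in \cite{EHL}.

\bigskip
\noindent{\bf Proof of Theorem \ref{tc}.}
Let $\DD$ be the set of droplets with at most $R$ sites. It is determined by $s^*$, and a site belongs to at most $C_R$ of its members. Put $\phi_i=\min\{\eps(F):i\in F\in\FF\}$, with $\min\emptyset=\infty$.

\medskip
\noindent{\it Step 1. One site.}
Fixing $s^*$ amounts to imposing $\eps(F)>0$ for all non-empty $F\in\FF$. Let $\E_i$ be the conditional expectation given $s^*$ and $(\kappa_j)_{j\ne i}$. Under this conditioning, $\kappa_i$ has a density proportional to $f(x)$ or $f(-x)$ on a half-line $]\tau,\infty[$, and $\phi_i=\kappa_i-\tau$. Integrating the derivatives of $f$ and of $(1+x^2)^{1/2}f$ from $x$ to $\infty$, we get from (\ref{f})
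$$f(x)\le C\int_x^\infty(1+|y|)f(y)\,dy,\qquad |f'(x)|\le C\int_x^\infty(1+y^2)f(y)\,dy .$$
The same holds for $f(-x)$. Hence, if $i$ belongs to some $F\in\FF$, the conditional density $p_i$ of $\phi_i$ satisfies, on $]0,\infty[$,
\begin{equation}\label{one}
p_i\le C\,\E_i(1+|\kappa_i|),\qquad |p_i'|\le C\,\E_i(1+\kappa_i^2).
\end{equation}
By (A2),
\begin{equation}\label{count}
\E\,\#\{i\in I^*:\phi_i\le\delta\}\le C\delta N .
\end{equation}
A set $F\in\FF$ with $\eps(F)\le\delta$ and $|F|>R$ contributes more than $R/2$ sites to this count. This proves the second bound in (\ref{size}).

\medskip
\noindent{\it Step 2. Low droplets do not meet.}
Let $D\in\DD$, $i\in D$ and $j\notin D$. The variable $\eps(D)$ does not involve $\kappa_j$, and $\eps(D)\le\delta$ implies $\phi_i\le\delta$. Applying (\ref{one}) first at $j$ and then at $i$, we obtain
\begin{equation}\label{two}
\P\big(\eps(D)\le\delta,\ \phi_j\le\delta\mid s^*\big)\le C\delta^2\,\E\big[(1+|\kappa_i|)(1+|\kappa_j|)\mid s^*\big].
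\end{equation}
Call $D\in\DD$ {\it $\delta$-crowded} if $\eps(D)\le\delta$ and some $F\in\FF$ with $\eps(F)\le\delta$ has a component $D'\ne D$ that is not separated from $D$. There are two cases. If $D'\not\subset D$, then $D'$ contains a site $j\notin D$ adjacent to $D$, and $\phi_j\le\delta$. If $D'\subset D$, then (A1) gives $D'\in\DD$ and $\eps(D')\le\eps(F)\le\delta$, while any $j\in D\setminus D'$ has $\phi_j\le\delta$. In both cases an event of the form (\ref{two}) occurs within distance $1$ of $D$. By (A2),
\begin{equation}\label{crowd}
\E\,\#\{\delta\hbox{-crowded droplets}\}\le C_R\delta^2N .
\end{equation}
The members of $\DD$ that have energy at most $\delta$ and are not $\delta$-crowded are pairwise separated, and each meets $I^*$. Together with (\ref{count}), this gives the first bound in (\ref{size}).

\medskip
\noindent{\it Step 3. The droplet energies are mixed Poisson.}
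Let $\Xi=\sum_{D\in\DD}\delta_{N\eps(D)}$. Let $g\ge0$ be continuous and supported in $[0,b]$, and assume $b/N\le\delta\le1$. Put $c(t)=\int_0^\infty(1-e^{-tg(x)})dx$. We claim that
\begin{equation}\label{lap}
\big|\E e^{-\Xi(g)}-\E e^{-c(1)\hat\rho}\big|\le C_gC_R\Big(\delta+\frac1{N\delta}\Big).
\end{equation}
For $t\in[0,1]$ let
$$G(\Xi,r)=\exp\big(-t\,\Xi(g)-r(c(1)-c(t))\big),\qquad u=ge^{-tg}.$$
Then $0\le G\le1$, the function $G$ is $b$-Lipschitz in $r\ge0$, and $\bar u:=\int u=c'(t)$. The two terms of (\ref{lap}) are the values of $\E G(\Xi,\hat\rho)$ at $t=1$ and $t=0$. Its derivative in $t$ is $B-A$, where
$$A=\E\sum_{D\in\DD}u(N\eps(D))\,G(\Xi-\delta_{N\eps(D)},\hat\rho),\qquad
B=\frac{\bar u}{N\delta}\,\E\sum_{D\in\DD}{\bf 1}_{\{\eps(D)\le\delta\}}G(\Xi,\hat\rho).$$

Choose a site $i(D)\in D\cap I^*$ as a function of $D$ and $s^*$. Let $\Gamma_D$ be the event $\{\eps(D)=\phi_{i(D)}\}$. Let $G_D$ be the value of $G$ when all droplets containing $i(D)$ are omitted from $\Xi$ and $\hat\rho$. Given $s^*$, neither $\Gamma_D$ nor $G_D$ depends on $\kappa_{i(D)}$. If $\eps(D)\le\delta$ and $D$ is not $\delta$-crowded, then $\Gamma_D$ holds. Indeed, the cheapest $F$ through $i(D)$ then has $D$ as a component, so that $\eps(F)\ge\eps(D)$.

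We replace the factor $G$ in $A$ and in $B$ by ${\bf 1}_{\Gamma_D}G_D$, and bound the errors.
\begin{itemize}
\item The omission changes $\hat\rho$ by at most $C_R/(N\delta)$. By (\ref{count}), this changes $A$ and $B$ by at most $C_gC_R/(N\delta)$.
\item In $A$, any other change concerns only $b/N$-crowded droplets. By (\ref{crowd}) they contribute at most $C_gC_R/N$.
\item In $B$, the $\delta$-crowded droplets contribute at most $C_gC_R\delta$. The measure $\Xi$ changes on $[0,b]$ only if $\phi_{i(D)}\le b/N$. By (\ref{count}), these terms contribute at most $C_gC_R/(N\delta)$.
\end{itemize}
After the replacement we apply $\E_{i(D)}$ to the term indexed by $D$. In $A$ and in $B$ it becomes ${\bf 1}_{\Gamma_D}G_D$ multiplied, respectively, by
$$\int u(Nx)\,p_{i(D)}(x)\,dx\qquad\hbox{and}\qquad\frac{\bar u}{N\delta}\int_0^\delta p_{i(D)}(x)\,dx .$$
Each of these is $\bar u/N$ times a weighted average of $p_{i(D)}$ over $[0,\delta]$. By (\ref{one}) and (A2), their differences add up in expectation to at most $C_gC_R\delta$. This proves (\ref{lap}).

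\medskip
\noindent{\it Step 4. Conclusion.}
Let $R\to\infty$ and $\delta\to0$ with $N$, so slowly that $R\le R_N$ and $C_R(\delta+1/(N\delta))\to0$. Under the additional hypothesis of the theorem, we can also arrange that $\hat\rho\to\rho$ in probability. By (\ref{size}), $\hat\rho$ is tight. Along a subsequence on which it converges in law to $\Theta$, (\ref{lap}) shows that $\Xi$ converges to a Poisson process of random intensity $\Theta$.

Fix $b$. By (\ref{size}) and (\ref{crowd}), with probability tending to one, every $F\in\FF$ with $\eps(F)\le b/N$ has at most $R$ sites, and no droplet is $b/N$-crowded. By (A1), these sets $F$ are then exactly the unions of members of $\DD$ with total energy at most $b/N$. So the spectrum coincides on $[0,b]$ with the subset sums of the atoms of $\Xi$. Taking subset sums is continuous for the vague topology, and the theorem follows. \hfill$\Box$

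\bigskip
\noindent{\bf Proof of Theorem \ref{t2}.}
The laws on the tori are tight and translation invariant. The Gibbs property passes to the limit, and so do the inequalities $K(\partial U)\ge0$ when $T=0$. Hence every limit point is a translation invariant state, and convergence will follow from uniqueness.

We write ${\rm D}(\cdot\|\cdot)$ for relative entropy and $W_2$ for the quadratic Wasserstein distance. We use Talagrand's inequality in the following form \cite{Ta,OV}. If $\nu$ is a probability measure on $\R^m$ with density $e^{-|x|^2/2-V(x)}$, where $V$ is smooth and convex, then for every probability measure $\nu'$
\begin{equation}\label{tal}
W_2(\nu',\nu)^2\le2\,{\rm D}(\nu'\|\nu).
\end{equation}

\noindent{\it Step 1. The entropy of a bond.}
Let
$$h(v)=\log(1+e^{-v})+\frac{v}{1+e^v},\qquad \int_0^\infty h(v)\,dv=\frac{\pi^2}6 .$$
This is the entropy of a two-point law whose weights have ratio $e^{-v}$. Consider the Gibbs measure at temperature $t>0$ on any finite graph. The entropy of $\s_x\s_y$ is $h(2|J_{xy}-a|/t)$, where $a$ depends only on the other couplings. Since $J_{xy}$ has a bounded density, the mean of this entropy is at most $Ct$. By subadditivity of entropy, for any connected set $U$ of vertices of our lattices,
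\begin{equation}\label{ent}
\E\,{\rm Ent}(\s_U)\le\log2+Ct|U| .
\end{equation}

\noindent{\it Step 2. Comparison with a free box.}
Let $\Lambda$ be a cube of side $n$. Let $H_\Lambda$ be the Hamiltonian of its internal edges, and $\mu_t=e^{-H_\Lambda/t}/Z_t$ its Gibbs measure. Let $P_t$ be the joint law of the internal couplings and of a sample of $\mu_t$. For a state $M$ at temperature $T$, let $M_\Lambda$ be the law of the same variables under $M$. We take $t=T$ if $T>0$, and $t=n^{-1/2}$ if $T=0$. We claim that
\begin{equation}\label{rel}
{\rm D}(M_\Lambda\|P_t)=o(n^d).
\end{equation}
The couplings have the same law under both measures, so only the conditional laws of the spins have to be compared. Put $Y=\sum_{e\in\partial\Lambda}|J_e|$, so that $\E Y\le Cn^{d-1}$.

Let $T>0$. Given all couplings and all spins outside $\Lambda$, the law of $\s_\Lambda$ has density at most $e^{2Y/T}$ with respect to $\mu_T$. By convexity of relative entropy, the left side of (\ref{rel}) is at most $Cn^{d-1}/T$.

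Let $T=0$. Since $\s$ is a ground state, $H_\Lambda(\s)\le\min H_\Lambda+2Y$. Also $\log Z_t+\min H_\Lambda/t\le{\rm Ent}(\mu_t)$. The entropy of a discrete law is non-negative, so (\ref{ent}) gives
$${\rm D}(M_\Lambda\|P_t)\le\E\big[-\log\mu_t(\s_\Lambda)\big]\le\log2+Ctn^d+Cn^{d-1}/t=O(n^{d-1/2}).$$

\noindent{\it Step 3. Log-concavity.}
Change variables from $(J,\s)$ to $(K,\s)$, where $K_{xy}=J_{xy}\s_x\s_y$. For fixed $\s$ this preserves both the Gaussian measure and the partition function. In the new variables, $P_t$ has density proportional to
$$\exp\Big(-\frac12|K|^2+\frac1t\sum_eK_e-\log Z_t(K)\Big).$$
This expression does not involve $\s$, and $\log Z_t$ is convex. Put $g_x=\s_x|\zeta_x|$, where the $\zeta_x$ are additional independent standard Gaussian variables. Under $P_t$, the vector $g$ is standard Gaussian and independent of $K$. Thus the law $\nu$ of $(K,g)$ under $P_t$ satisfies (\ref{tal}). Passing from $(J,\s)$ to $(K,g)$ does not change the relative entropy. By (\ref{rel}), the law of $(K,g)$ in $\Lambda$ under $M$ is therefore at squared distance $o(n^d)$ from $\nu$.

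\medskip
\noindent{\it Step 4. Uniqueness and continuity.}
Let $M$ and $M'$ be translation invariant states at temperature $T$. By Step 3 and the triangle inequality, they can be coupled in $\Lambda$ so that
$$\E\big(|K-K'|^2+|g-g'|^2\big)=o(n^d).$$
Let $\psi$ be a bounded Lipschitz function of finitely many coordinates of $(K,g)$. Average it over its translates supported in $\Lambda$, and apply the Cauchy--Schwarz inequality. This gives $M(\psi)-M'(\psi)=o(1)$ as $n\to\infty$. So $(K,g)$ has the same law under $M$ and $M'$. Since $(J,\s)$ is a function of $(K,g)$, we have $M=M'$.

If $T_j\to T$, any limit point of $M_{T_j}$ is a translation invariant state at temperature $T$. For $T=0$ this follows from $M_{t}(K(\partial U)<-a)\le e^{-2a/t}$. Uniqueness then gives continuity.

Let $p(\beta)=\lim N^{-1}\E\log\sum_\s e^{-\beta H(\s)}$. This limit exists by the usual decomposition into boxes. The derivatives of the finite volume functions converge to $d\,M_{1/\beta}(K_e)$, because $|K_e|=|J_e|$ is uniformly integrable. For the same reason this limit is continuous in $\beta$. Hence $p$ is $C^1$ for $\beta>0$, and the limit $S(1/\beta)=p(\beta)-\beta p'(\beta)$ exists. \hfill$\Box$

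\bigskip
The proofs of Theorems \ref{t1} and \ref{t3} use an elementary lemma, which is proved in the Appendix.

\begin{lem}\label{l1}
Let ${\cal S}\subset\{-1,1\}^m$ have at least three elements, and let $W:{\cal S}\to\R$. Put $X_s=J\cdot s+W(s)$, where $J$ is a standard Gaussian vector. Let $X_{s^1}>X_{s^2}>X_{s^3}$ be the three largest values, and put $x=X_{s^1}-X_{s^2}$, $y=X_{s^1}-X_{s^3}$. For any set ${\cal R}$ of pairs there is $r\in[0,C]$ such that, for all $\delta>0$,
$$\P(y\le\delta)\le C\delta^2,\qquad
\big|\P\big((s^1,s^2)\in{\cal R},\ x\le\delta\big)-r\delta\big|\le C\delta^2 .$$
The constant $C$ depends only on $m$.
\end{lem}

We apply it as follows. Let $B$ be a cube of side $\ell$ in a large torus, and let $\hat B$ be the concentric cube of side $\ell+2$. The shell $\hat B\setminus B$ is connected because $d\ge2$. Let ${\cal S}$ be the set of values of $s=(\s_x\s_y)$ on the internal edges of $\hat B$. Condition on the couplings of all other edges. The Gibbs law of $s$ is then proportional to $e^{X_s/T}$, where $W(s)$ is $T$ times the logarithm of the partition function of the other edges at fixed $s$. For $T=0$, $W(s)$ is the corresponding maximum and the ground state has $s=s^1$.

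Write $s\sim s'$ if $s$ and $s'$ differ by flipping the spins of a set $U\subset B$. In that case $W(s)=W(s')$, so that $X_s-X_{s'}=2K(\partial U)$, with $K$ computed at $s$.

\bigskip
\noindent{\bf Proof of Theorem \ref{t1}.}

\noindent{\it Step 1. The criterion applies.}
Let $I$ be the set of edges of the torus, with plaquette adjacency. Put $\omega_e=2J_e$, $s=\{xy:\s_x=\s_y\}$ and $I^*=I$. Then $X=-H$ up to a term independent of $\s$. The family $\FF$ consists of the cuts $\partial U$, and $\eps(F)=2K(F)$. Assumption (A2) is clear.

A component $D$ of a cut meets each plaquette in an even number of edges. If $|D|<L$, it also avoids a closed straight line in each direction. The plaquettes and these lines generate all cycles, so $D$ is a cut. Cuts are closed under symmetric difference, and (A1) follows with $R_N=L-1$. For fixed $R$ and large $L$, the droplets with at most $R$ edges are the projections of the contours with at most $R$ edges.

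\medskip
\noindent{\it Step 2. The intensity converges.}
Let $D=\partial U$ be a contour, with $U\subset B$. On the torus at $T=0$, the event $\{2K(D)\le\delta\}$ agrees, outside $\{y\le\delta\}$, with the event that $x\le\delta$ and that $s^2$ is obtained from $s^1$ by flipping $U$. By Lemma \ref{l1},
$$|\P(2K(D)\le\delta)-r_L\delta|\le C_D\delta^2$$
for a bounded sequence $r_L$. The law of $K(D)$ has no atoms, since $K(D)$ is one of finitely many signed sums of couplings. By Theorem \ref{t2}, the probability converges to $M_0(2K(D)\le\delta)$. Hence the limits $\rho_D$ in (\ref{rho}) exist, and
\begin{equation}\label{rd}
M_0(2K(D)\le\delta)=\rho_D\delta+O(\delta^2).
\end{equation}

The measure $M_0$ is ergodic. Indeed, condition it on an invariant event of positive probability. The law of $J$ does not change, since it is ergodic. We thus obtain a translation invariant state, which must be $M_0$.

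A spatial average over the torus is an average of spatial averages over boxes of a fixed size. Theorem \ref{t2} and the $L^1$ ergodic theorem therefore give
$$\hat\rho_N(R,\delta)\to\sum_{|D|\le R}\delta^{-1}M_0(2K(D)\le\delta)\qquad\hbox{in }L^1,$$
where the sum is over contours modulo translations. As $\delta\to0$ and then $R\to\infty$, the right side tends to $\rho$. This number is finite by (\ref{size}). By Theorem \ref{tc}, it only remains to show that $\rho>0$.

\medskip
\noindent{\it Step 3. The intensity is positive.}
On the torus at $T=0$, the law of $K$ is the standard Gaussian measure $\lambda$ conditioned on the cone
$${\cal C}=\{K:\ K(F)>0\hbox{ for all non-empty cuts }F\}.$$
This is the change of variables used for Theorem \ref{t2}. Take $B=\{0\}$. Let $D_0=\partial B$, which is a contour, and let $F_0$ be the set of edges with both ends in the shell $\hat B\setminus B$. Choose $a$, independently of $L$, so that $|J_e|\le a$ on $D_0\cup F_0$ with probability at least $1/2$.

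Take $K\in{\cal C}$ with $|K_e|\le a$ on $D_0\cup F_0$. Add $4da+1$ to its coordinates in $F_0$. Replace its coordinates in $D_0$ by any values in $[-a,a]$ with a positive sum. The result is again in ${\cal C}$, as one sees by looking at three kinds of cuts.
\begin{itemize}
\item A cut that splits the shell contains an edge of $F_0$. It gains at least $4da+1$ on $F_0$ and loses at most $4da$ on $D_0$.
\item A cut that does not split $\hat B$ keeps its weight.
\item Any other cut is the disjoint union of $D_0$ and a possibly empty cut of the second kind.
\end{itemize}
The shift on $F_0$ changes the Gaussian density by a bounded factor. The new values on $D_0$ that satisfy $0<2K(D_0)\le\delta$ have Gaussian measure at least $c\delta$, for $\delta\le1$. Therefore
$$\lambda\big({\cal C}\cap\{2K(D_0)\le\delta\}\big)\ge c'\delta\,\lambda({\cal C}),$$
with $c'>0$ independent of $L$. So $\rho\ge\rho_{D_0}\ge c'$.

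The point process of the $N\Delta_k$ thus converges to $\QQ_\rho$, which gives the first assertion. The second follows from it and from (\ref{size}). \hfill$\Box$

\bigskip
\noindent{\bf Proof of Theorem \ref{t3}.}

\noindent{\it Step 1. Reduction to a cube.}
Let $L$ be a multiple of $\ell+1$. The vertices with a coordinate divisible by $\ell+1$ form a connected set of size at most $dN/\ell$. Its complement consists of cubes of side $\ell$, whose spins are conditionally independent given the spins of that set. Let $h_L(T)$ be the mean conditional entropy of $\s_B$ given the spins outside $B$. By the chain rule and (\ref{ent}),
\begin{equation}\label{s1}
\limsup_{L\to\infty}\Big|S(T)-\frac{h_L(T)}{(\ell+1)^d}\Big|\le\frac{CT}{\ell},
\end{equation}
where $C$ depends only on $d$.

\medskip
\noindent{\it Step 2. The entropy of a cube.}
In the setting described after Lemma \ref{l1}, $h_L(T)$ is the mean entropy of $s$ given its class for $\sim$. Up to $C_\ell e^{-y/T}$ in total variation, the Gibbs law of $s$ is the law on $\{s^1,s^2\}$ whose weights have ratio $e^{-x/T}$. On a finite set, entropy is H\"older continuous of order $1/2$. Hence the conditional entropy equals
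$${\bf 1}_{\{s^1\sim s^2\}}\,h(x/T)+O(e^{-y/2T}).$$
Apply Lemma \ref{l1} with ${\cal R}=\{(s,s'):s\sim s'\}$. Let $r_{L,T}$ be the mean of the resulting $r$ over the couplings outside $\hat B$. The error term above has mean $O(T^2)$. Integrating the main term by parts, we get
\begin{equation}\label{s2}
\Big|h_L(T)-\frac{\pi^2}6\,T\,r_{L,T}\Big|\le C_\ell T^2 .
\end{equation}

\noindent{\it Step 3. Identification of the constant.}
Put $m_B=\min\{2K(\partial U):\emptyset\ne U\subset B\}$, computed at a Gibbs sample. The sample has $s=s^1$ except with probability at most $C_\ell\E e^{-x/T}\le C_\ell T$. When $s=s^1$ and $y>\delta$, the events $\{m_B\le\delta\}$ and $\{s^1\sim s^2,\ x\le\delta\}$ coincide. Therefore
\begin{equation}\label{s3}
\big|r_{L,T}-\delta^{-1}\P(m_B\le\delta)\big|\le C_\ell(\delta+T/\delta).
\end{equation}
By Theorem \ref{t2}, the probability here tends to $M_0(m_B\le\delta)$ as $L\to\infty$ and then $T\to0$.

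For $U\subset B$, each component of $\partial U$ is a contour $\partial U'$. We have $U'\subset B$, since the complement of $B$ is connected. Under $M_0$ all contours have non-negative energy, so $m_B$ is the least energy of such a contour. By the first bound of Lemma \ref{l1}, two different ones both have energy at most $\delta$ with probability $O(\delta^2)$. So (\ref{rd}) gives
$$M_0(m_B\le\delta)=\rho(B)\,\delta+O(\delta^2),\qquad\hbox{where}\quad \rho(B)=\sum_{U\subset B:\ \partial U\ {\rm a\ contour}}\rho_{\partial U}.$$
Combine this with (\ref{s1})--(\ref{s3}), and let $\delta\to0$. We obtain
$$\limsup_{T\to0}\Big|\frac{S(T)}T-\frac{\pi^2}6\,\frac{\rho(B)}{(\ell+1)^d}\Big|\le\frac C\ell .$$
By dominated convergence, $\rho(B)/(\ell+1)^d\to\rho$ as $\ell\to\infty$. This proves the first assertion.

\medskip
\noindent{\it Step 4. Counting levels.}
By Gaussian concentration, $N^{-1}\log\sum_\s e^{-\beta H(\s)}$ and $N^{-1}\min H$ converge in probability to $p(\beta)$ and $e_0$. By Theorem \ref{t2}, $p$ is differentiable on $]0,\infty[$. Its derivative tends to $0$ at $0$ and to $|e_0|$ at $\infty$. The G\"artner--Ellis theorem \cite{DZ}, applied along almost surely convergent subsequences, gives the convergence in the statement, with
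$$\Sigma(u)=\inf_{\beta>0}\big\{\beta u+p(\beta)+\beta e_0\big\}.$$
The function $Tp(1/T)$ has derivative $S(T)$ and tends to $-e_0$ as $T\to0$. Hence
$$p(\beta)+\beta e_0=\beta\int_0^{1/\beta}S(T)\,dT=\frac{\pi^2\rho}{12\beta}\,(1+o(1)),\qquad\beta\to\infty .$$
The left side is non-increasing in $\beta$, so for small $u$ only large $\beta$ matter in the infimum. It follows that $\Sigma(u)\sim2\sqrt{\pi^2\rho u/12}=\pi\sqrt{\rho u/3}$. \hfill$\Box$

\bigskip
\noindent{\bf Proof of Theorem \ref{t4}.}

\noindent{\it Step 1. The criterion applies.}
Let $I$ be the set of points $(n,x)$, $1\le n\le N$, that a path can reach. Two of them are adjacent if $|n-n'|\le1$ and $|x-x'|_1\le2$. Identify a path with its set of sites, and put $\omega=\eta$ and $I^*=s^*$.

The components of $s\triangle s^*$ correspond to the maximal time intervals on which the two paths differ. Each of these excursions can be made or undone on its own. The time intervals of two separated droplets are neither overlapping nor consecutive, because each droplet contains the sites of $s^*$ in its interval. Such droplets can therefore be combined, and (A1) holds.

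Exactly half of each $F\in\FF$ lies in $s^*$. The sites within distance $r$ of $s^*$ are covered by boundedly many translates of $s^*$. For each translate, Jensen's inequality and a sum over all paths bound the mean of $\sum\omega_i^2$ by $c^{-1}N\log(2d\,\E e^{c\eta^2})$. This gives (A2).

By Theorem \ref{tc}, it remains to show that $\Theta>0$ almost surely. This will follow if we prove
\begin{equation}\label{gap}
\limsup_{N\to\infty}\P(\Delta_2>b/N)\le C/b\qquad\hbox{for all }b>0 .
\end{equation}
Indeed, the set of point measures with only one point in $[0,b]$ is open, so (\ref{gap}) gives $\P(\Theta=0)\le C/b$.

\medskip
\noindent{\it Step 2. The optimal path has many corners.}
A path $\gamma$ has a {\it corner} at time $n$, $2\le n\le N-1$, if its steps $n$ and $n+1$ differ. Let $v_-,v,v_+$ be its sites at times $n-1,n,n+1$. Exchanging the two steps replaces $v$ by another site $v'$ and changes nothing else. Call the corner {\it good} if the weights at $v_-,v,v',v_+$ all lie in $[-a,a]$. We claim that, for suitable $c_0>0$ and $a$, the optimal path has at least $c_0N$ good corners with probability tending to one.

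The greedy path shows that the largest energy exceeds $(\E\eta+c_1)N$ with high probability, for some $c_1>0$. A fixed path reaches this value with exponentially small probability. For small $c_0$, a union bound then shows that no path with fewer than $2c_0N$ corners reaches it.

Next fix a path and one of the four roles $v_-,v,v',v_+$. The probability that more than $c_0N/4$ of the sites in this role have weight outside $[-a,a]$ is at most $2^N\P(|\eta|>a)^{c_0N/4}$. For large $a$ this is $o((2d)^{-N})$, and the claim follows.

\medskip
\noindent{\it Step 3. Creating a small gap.}
Let $N\ge b$. Let $A_{\gamma,n}$ be the event that $\gamma$ is optimal, that it has a good corner at time $n$, and that $\Delta_2>b/N$. Modify an environment of $A_{\gamma,n}$ in two ways: add $2a+1$ to the weights at $v_-$ and $v_+$, and replace $\omega_{v'}$ by any value in $]\omega_v-b/N,\omega_v[$. Let $A'_{\gamma,n}$ be the set of environments obtained in this way. Since $f$ is continuous and positive,
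$$\P(A'_{\gamma,n})\ge c\,\frac bN\,\P(A_{\gamma,n}).$$

The modification raises $\omega_{v'}$ by at most $2a$. Hence the deficit, relative to $\gamma$, does not decrease for a path that misses one of $v_-,v',v_+$. Consider now a path through all three sites. Its deficit is $\omega_v-\omega_{v'}$, plus the deficit of the same path with $v'$ replaced by $v$. The latter path is either $\gamma$ or has deficit greater than $b/N$.

So on $A'_{\gamma,n}$ the best path is $\gamma$, and the second best is $\gamma$ with the corner at time $n$ reversed. The events $A'_{\gamma,n}$ are therefore disjoint. By Step 2,
$$1\ge\sum_{\gamma,n}\P(A'_{\gamma,n})\ge c\,c_0\,b\,\big(\P(\Delta_2>b/N)-o(1)\big),$$
which is (\ref{gap}).

Thus $(N\Delta_k)$ converges to $(Q_k/\Theta)$ along subsequences, with $0<\Theta<\infty$. The law of the limiting ratios does not involve $\Theta$, so the ratios converge along the full sequence. The last assertion follows from (\ref{size}). \hfill$\Box$

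\section{Appendix}

\noindent{\it Proof of Lemma \ref{l1}.}
Three distinct vertices $s,s',s''$ of a cube are affinely independent. The pair $(X_s-X_{s'},X_{s''}-X_{s'})$ therefore has a density bounded by a constant that depends only on $m$, whatever $W$ is. Summing over triples gives the first bound.

For the second bound it suffices to treat ${\cal R}=\{(s,s')\}$, with $s\ne s'$. Write
$$J=J^\perp+\zeta\,\frac{s-s'}{|s-s'|},$$
where $\zeta$ is a standard Gaussian variable independent of $J^\perp$. Then $X_s-X_{s'}=|s-s'|(\zeta-\zeta_0)$ for a deterministic $\zeta_0$. Let $A$ be the event that, when $\zeta$ is replaced by $\zeta_0$, we have $X_{s''}<X_{s'}$ for all $s''\ne s,s'$. It depends only on $J^\perp$.

On $\{0\le X_s-X_{s'}\le\delta\}$, this replacement changes each $X_{s''}-X_{s'}$ by at most $\sqrt m\,\delta$. Consider the two events
$$\{s^1=s,\ s^2=s',\ x\le\delta\}\qquad\hbox{and}\qquad A\cap\{0\le X_s-X_{s'}\le\delta\}.$$
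Up to a null set, they can differ only if $|X_s-X_{s'}|\le\delta$ and $|X_{s''}-X_{s'}|\le\sqrt m\,\delta$ for some third $s''$. This has probability at most $C\delta^2$.

Let $\varphi$ be the standard Gaussian density. By independence, and since $\varphi'$ is bounded, the second event has probability
$$\P(A)\,\frac{\varphi(\zeta_0)}{|s-s'|}\,\delta+O(\delta^2),$$
uniformly in $\zeta_0$. This proves the lemma with $r=\P(A)\varphi(\zeta_0)/|s-s'|$. \hfill$\Box$

\end{document}
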